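# Convergence to a single pulsating front, with the sharp logarithmic delay, in periodic media of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behaviour of spreading solutions, with compactly supported data, of periodic reaction–diffusion–advection equations in $\mathbb R^N$. The reaction is monostable (no KPP condition is assumed), of ignition type, or bistable with positive front speeds. In almost every direction the solution converges to one pulsating front, evaluated at time $t-\gamma\log t-\mathrm{const}$. We compute $\gamma$ for pulled, pushmi-pullyu and pushed fronts. In the pushed case, $\gamma$ is the curvature of the Wulff shape contracted with a transverse diffusivity of the front. We also prove that the Wulff shape is strictly convex.

## 1. Introduction

### 1.1 Setting and quoted results

Consider
$$u_t=Lu+f(x,u),\qquad L=\operatorname{div}(A(x)\nabla\,\cdot)+q(x)\cdot\nabla,\qquad x\in\mathbb R^N,\ N\ge1. \tag{1.1}$$
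The coefficients are $C^\infty$ and $\mathbb Z^N$-periodic in $x$. The matrix $A$ is symmetric positive definite, and $q$ is divergence free with zero mean. We assume $f(x,0)=f(x,1)=0$, $f_u(x,1)<0$, and one of the following.

- **(M)** $f>0$ for $0<u<1$, and $f_u(x,0)>0$.
- **(I)** For some $u_*\in(0,1)$, $f=0$ for $u\le u_*$ and $f>0$ for $u_*<u<1$.
- **(B)** $f_u(x,0)<0$, and there is a pulsating front with positive speed in every direction.

Given a unit vector $e$ and a speed $c>0$, put $p=e/c$ and $z=p\cdot x-s$, where $s$ is time. A function of $(s,x)$ is *pulsating* if it is invariant under $(s,x)\mapsto(s+p\cdot n,x+n)$ for $n\in\mathbb Z^N$. Equivalently, it is a function of $(z,x)\in\mathbb R\times\mathbb T^N$. A *pulsating front* is a pulsating solution $0<V<1$ that tends to $1$ as $z\to-\infty$ and to $0$ as $z\to+\infty$.

For $k\in\mathbb R^N$, define $\mu(k)$ and the periodic function $\psi_k>0$ by
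$$(L+f_u(x,0))(e^{-k\cdot x}\psi_k)=\mu(k)e^{-k\cdot x}\psi_k .$$

Throughout, $u$ is an *invading solution*: $0\le u_0\le1$ has compact support, and $u\to1$ locally uniformly as $t\to\infty$. Invasion holds for all nonzero data under (M), and for sufficiently large data otherwise [11]. Besides standard parabolic theory, we use three known facts.

**(K1)** [1, 5, 11, 12] In each direction $e$ there is a front $V$ with minimal speed $c^*(e)>0$. It satisfies $V_s>0$, and $c^*$ is continuous.

**(K2)** (Freidlin–Gärtner formula [17].) Let
$$\Sigma=\{e/c^*(e):|e|=1\},\qquad T(x)=\max_{p\in\Sigma}p\cdot x .$$
For each $\varepsilon>0$, as $t\to\infty$, $u\to1$ uniformly on $\{T(x)\le(1-\varepsilon)t\}$ and $u\to0$ uniformly on $\{T(x)\ge(1+\varepsilon)t\}$. The set $\mathcal W=\{T\le1\}$ is the *Wulff shape*.

**(K3)** Under (M), $c^*(e)\ge c_0(e):=\min_{r>0}\mu(re)/r$ [12, Prop. 1.2]. Let $p=e/c^*(e)$ and $z\to+\infty$.

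- If $c^*(e)=c_0(e)$, the equation $\mu(\lambda p)=\lambda$ has a unique root $\lambda>0$, and $\log V\sim-\lambda z$ [12, Thm. 1.5].
- If $c^*(e)>c_0(e)$, the equation $\mu(rp)=r$ has two roots $0<r_-<r_+$, and $V\sim Ce^{-r_+z}\psi_{r_+p}$ [10, Thm. 1.2].

### 1.2 Results

The first result treats the case left open by Guo [10].

**Theorem A.** *Assume (M) and $c^*(e)=c_0(e)$. Then, for some $\varepsilon>0$,*
$$V=e^{-\lambda z}\psi_{\lambda p}(x)\big(\kappa_1Z+\kappa_0+O(e^{-\varepsilon z})\big)\qquad(z\to+\infty),$$
*where $Z-z$ is a periodic function of $x$, and either $\kappa_1>0$ or $\kappa_1=0<\kappa_0$.*

Call the front *pulled* if $\kappa_1>0$ and *pushmi-pullyu* if $\kappa_1=0$. These are the *critical* cases. Call it *pushed* in all other cases, including (I) and (B). We label the three types by $d=3$, $d=1$ and $d=0$ respectively.

A point $\xi\in\partial\mathcal W$ is *regular* if $\mathcal W$ has an interior tangent ball there. This means that, for some $p$ with $p\cdot\xi=1$,
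$$T(x)\le p\cdot x+C|x-\xi|^2\quad\text{near }\xi. \tag{1.2}$$
Then $p=\nabla T(\xi)\in\Sigma$. Since $T$ is convex and homogeneous, Alexandrov's theorem shows that almost every ray from the origin meets $\partial\mathcal W$ at a regular point.

**Theorem B (main theorem).** *Let $\xi$ be regular, $p=\nabla T(\xi)$, $V$ a corresponding front, and $y=x-(p\cdot x)\xi$. There are a number $\gamma$ and a smooth convex function $\Phi$ on $p^\perp$ with the following property. For every invading solution $u$ there is $\tau_\infty\in\mathbb R$ such that, for every $M>0$,*
$$\lim_{t\to\infty}\ \sup_{p\cdot x\ge0,\ |y|\le M\sqrt t}\Big|u(t,x)-V\big(t-\gamma\log t-\Phi(y/\sqrt t)-\tau_\infty,\ x\big)\Big|=0 .$$
*The coefficient is*
$$\gamma=\begin{cases}(N+2)/(2\lambda)&\text{if $V$ is pulled},\\ N/(2\lambda)&\text{if $V$ is pushmi-pullyu},\\ \operatorname{tr}\big(D\,\nabla^2T(\xi)|_{p^\perp}\big)&\text{if $V$ is pushed}.\end{cases}$$
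*In the last line, $D$ is the positive definite matrix (2.6), and $\gamma>0$ if and only if $N\ge2$.*

In particular, the level sets of $u$ cross the ray through $\xi$ at $(t-\gamma\log t)\xi+O(1)$.

**Theorem C.** *The Wulff shape is strictly convex. Every critical $p\in\Sigma$ equals $\nabla T(\xi)$ for some regular $\xi$. At a regular point with a pushed front, $T|_{\xi+p^\perp}$ has a second-order expansion with positive definite Hessian.*

Non-regular points, such as the corners that can occur under (B) (see [11, §1.2]), are not treated here.

### 1.3 Previous work

*Homogeneous media.* The KPP delay is due to Bramson [6] and Gärtner [8], and [16] gives the constant term in $\mathbb R^N$. For bistable and pushed fronts see [7, 19, 21]. One-dimensional pulled and pushmi-pullyu fronts without the KPP condition are treated in [2, 3, 9].

*Periodic KPP equations.* For $N=1$, Hamel, Nolen, Roquejoffre and Ryzhik [13] obtained the delay, and convergence up to a bounded time-dependent shift. Lubetzky, Thornett and Zeitouni [15] identified the limit for one-dimensional branching Brownian motion. Shabani [20] obtained the coefficient $(N+2)/(2\lambda)$ in $\mathbb R^N$, with an $O(1)$ error. See [14] for periodic lattices.

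*Periodic equations beyond KPP.* Guo [10] proved stability of pushed fronts when there is one unbounded variable. For $N\ge2$, under (I) or (B), Guo, Hamel and Rossi [11] proved that front profiles appear along some sequences of times and points. Convergence to fronts in this setting is described as a fundamental open problem in [11, 18]. To my knowledge, the interface had been located only up to $o(t)$.

Theorem B gives full convergence, with the position known up to $o(1)$, for all three classes of reactions. To my knowledge, the existence of $\tau_\infty$ is new for $N\ge2$ even in the periodic KPP case.

### 1.4 Method

We delay the front by a slowly varying time $\Theta$ and derive a viscous Hamilton–Jacobi equation for $\Theta$. It is posed on $p^\perp$ in the pushed case. It is posed on a half-space in the critical cases, with an oblique boundary condition if $d=1$ and a Bessel drift if $d=3$. Proposition 3.1 turns its strict sub- and supersolutions into barriers for (1.1). The barriers are placed in a thin cone around the ray, on whose boundary $o(t)$ information suffices. This gives the delay up to $O(1)$, and an improvement-of-oscillation argument then gives the constant.

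The additive corrections follow Fife and McLeod [7]. The corrector expansion is in the spirit of Barles and Souganidis [4], and Section 7 uses the sliding method as in [5, 13].

## 2. Linear analysis of a front

In Sections 2–4, $p\in\Sigma$ is arbitrary and $V$ is a corresponding front. Put $h=V_s$ and
$$\Gamma(v,w)=A\nabla v\cdot\nabla w,\qquad B(v,w)=h^{-1}\partial_s\big(h\,\Gamma(v,w)\big).$$

The pulsating symmetry moves any point into the past. Hence the strong maximum principle and the Harnack inequality hold for pulsating functions in their elliptic form. Applying Harnack and Schauder estimates to $V$, $1-V$ and $h$ gives, for derivatives of any order $j\ge1$,
$$|\partial^jV|\le C_j\min(V,1-V),\qquad|\partial^jh|\le C_jh. \tag{2.1}$$
The basic operator is
$$Pw:=h^{-1}(\partial_s-L-f_u(x,V))(hw)=w_s-Lw-2\Gamma(\log h,w).$$
Its coefficients are bounded with all their derivatives, and $P(vw)=vPw+wPv-2\Gamma(v,w)$.

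### 2.1 Critical tails

Let $e_k=e^{\mu(k)s-k\cdot x}\psi_k$ and $P^k=\partial_s-L-2\Gamma(\log e_k,\cdot)$. Set
$$Y^k=x-s\nabla\mu(k)-\nabla_k\log\psi_k,\qquad D^k=\tfrac12\nabla^2\mu(k),\qquad\vartheta^k=\tfrac12\nabla_k^2\log\psi_k .$$
Since $P^k$ annihilates $e_k^{-1}\nabla_ke_k$ and $e_k^{-1}\nabla_k^2e_k$,
$$P^kY^k=0,\qquad P^k\vartheta^k_{ij}=\Gamma(Y_i^k,Y_j^k)-D^k_{ij}. \tag{2.2}$$
The matrix $D^k$ is positive definite. Indeed, if $D^k\eta\cdot\eta\le0$, the periodic function $\vartheta^k\eta\cdot\eta$ is a supersolution, hence constant. Then $\nabla(\eta\cdot Y^k)=0$, so $\eta=0$.

In the critical cases, write $P_0,Y,D,\vartheta,\psi$ for these objects at $k=\lambda p$. Put $\xi=\nabla\mu(\lambda p)$ and $Z=p\cdot Y$. Since $\lambda$ minimizes $\mu(rp)/r$, we have $p\cdot\xi=1$. So $Z-z$ is a periodic function of $x$.

**Lemma 2.1.** *Let $w$ be smooth and pulsating on $\{z\ge0\}$. Suppose that, together with all derivatives, $w=O(e^{\varepsilon z})$ for every $\varepsilon>0$ and $P_0w=O(e^{-\varepsilon_0z})$ for some $\varepsilon_0>0$. Then $w=\kappa_1Z+\kappa_0+O(e^{-\varepsilon z})$, with all derivatives, for some $\varepsilon>0$.*

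*Proof.* Cut $w$ off so that it vanishes for $z\le0$. Its Laplace transform in $z$ satisfies $P_0(\tau)\hat w=\widehat{P_0w}$ for $\operatorname{Re}\tau>0$. Here $P_0(\tau)\varphi=e^{-\tau z}P_0(e^{\tau z}\varphi)$ is an analytic family of elliptic operators of index zero on $\mathbb T^N$. The right side is holomorphic for $\operatorname{Re}\tau>-\varepsilon_0$ and decays rapidly on vertical lines.

Let $|\operatorname{Re}\tau|\le1$, $\kappa=\operatorname{Im}\tau$ and $\nabla_\kappa=\nabla+i\kappa p$. Then
$$P_0(\tau)=-i\kappa-\nabla_\kappa\cdot A\nabla_\kappa+O(1)\cdot\nabla_\kappa+O(1).$$
The real and imaginary parts of the energy identity bound $P_0(\tau)^{-1}$ on $L^2$, uniformly for large $|\kappa|$.

If $v=e^{i\kappa z}\varphi\ne0$ solves $P_0v=0$, then $|v|^2$ is periodic and $P_0|v|^2=-2\Gamma(v,\bar v)\le0$. So $\nabla v=0$, hence $v_s=0$ and $\kappa=0$. By analytic Fredholm theory, $0$ is the only pole of $P_0(\tau)^{-1}$ in some strip $|\operatorname{Re}\tau|\le\varepsilon$.

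Shift the inversion contour to $\operatorname{Re}\tau=-\varepsilon$. This gives $w=w_0+O(e^{-\varepsilon z})$ in $L^2(\mathbb T^N)$, where the residue $w_0$ is a polynomial in $z$ with periodic coefficients and $P_0w_0=0$. Interior estimates give the same bound pointwise and for derivatives.

It remains to find such polynomials, using that $\partial_z$ commutes with $P_0$. In degree $0$ they are constant. In degree $1$ they are therefore $\kappa_1Z+\kappa_0$. One of degree $2$ would be $\kappa_2Z^2+\kappa_1Z+\varphi(x)$ with $P_0\varphi=2\kappa_2\Gamma(Z,Z)$, and the maximum principle forces $\kappa_2=0$. Higher degrees are excluded by differentiation. ∎

*Proof of Theorem A.* By (K3) and (2.1), Lemma 2.1 applies to $w=V/(e^{-\lambda z}\psi)$, since $P_0w=O(e^{\lambda z}V^2)$. The relation $\log V\sim-\lambda z$ excludes $\kappa_1=\kappa_0=0$, and positivity gives the signs. ∎

Put $\bar z=1+z_+$. Let $\nu=\bar z^{-2}$ if $d=1$ and $\nu=\bar z^{-1}$ if $d=3$. After adding a constant vector to $Y$, we have $h=Ce^{-\lambda z}\psi\,(Z^{(d-1)/2}+O(e^{-\varepsilon z}))$. Thus, for large $z$,
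$$P=P_0-(d-1)Z^{-1}\Gamma(Z,\cdot)+O(e^{-\varepsilon z})\cdot\nabla,\qquad h_s/h=\lambda+O(\nu). \tag{2.3}$$
For a function $\varphi(Z)$, put $\varphi_2=\varphi''+(d-1)\varphi'/Z$ and $\varphi^\sharp=\varphi+\varphi_2\,\vartheta p\cdot p$. For the powers and logarithms used below, (2.2) and (2.3) give
$$P\varphi^\sharp=-(Dp\cdot p)\,\varphi_2\,(1+O(1/z))\qquad(z\to+\infty). \tag{2.4}$$

### 2.2 Stable ends

Call the end $z\to-\infty$ *stable*. If $d=0$, call the end $z\to+\infty$ stable too.

Since $f_u(x,1)<0$, the maximum principle gives $1-V\le Ce^{\varepsilon z}$. If $d=0$, there are $0<r<r'$ with $\mu(rp)<r$ and $V\le Ce^{-r'z}$. Under (M) this follows from (K3). Under (I) we have $\mu(0)=0$ and $\nabla\mu(0)=0$, and under (B) we have $\mu(0)<0$. In both cases $\mu(rp)<r$ for all small $r>0$, and one compares $V$ with $Ce^{-r'z}\psi_{r'p}+\varepsilon$ for large $z$.

Fix a smooth pulsating $g\ge0$ with $g=1$ for $z\le-1$. For $z\ge0$, let $g=e^{-rz}\psi_{rp}$ if $d=0$, and $g=0$ otherwise. Put $J=g/h$. For $R$ large, the stable ends $\{\pm z\ge R\}$ satisfy
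$$(\partial_s-L-f_u(x,V))g\ge cg,\qquad PJ\ge cJ,\qquad e^{c|z|}\le J\le e^{C|z|}. \tag{2.5}$$

### 2.3 Cell problems

For $d\in\{0,1\}$, let $\mathcal S$ be the space of smooth pulsating functions that, with all derivatives, are $O(e^{\varepsilon|z|})$ for every $\varepsilon>0$. If $d=1$, we also require them and their derivatives to decay exponentially as $z\to+\infty$.

**Lemma 2.2.** *Let $d\in\{0,1\}$. There is a smooth pulsating $\omega\ge0$, compactly supported in $z$, with the following property. For each $F\in\mathcal S$ there is a unique number $\ell(F)$ such that $P\chi=F-\ell(F)\omega$ has a solution $\chi\in\mathcal S$. If $F\ge0$ and $F\not\equiv0$, then $\ell(F)>0$.*

*Proof.* In the stable ends, $PJ^\varepsilon\ge c\varepsilon J^\varepsilon$ for $0<\varepsilon\le1$. If $d=1$, enlarge $R$ so that, by (2.4), $P(\sqrt Z)^\sharp>0$ and $P(-1/Z)^\sharp\ge cz^{-3}$ for $z\ge R$. Adding small multiples of $J$ and $(\sqrt Z)^\sharp$ in the ends yields the following principle.

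(∗) *Let $w$ be pulsating with $Pw\ge0$. Suppose $w=o(J)$ in the stable ends and, if $d=1$, that $w$ is bounded below for $z\ge0$. Then $w$ attains its infimum in $\{|z|\le R\}$, and so is constant.*

This gives the uniqueness and positivity of $\ell$.

For existence, choose $\omega>0$ on $\{|z|\le R\}$. Take a smooth nonnegative pulsating function equal to $J^\varepsilon$ in the stable ends and, if $d=1$, to $2+(-1/Z)^\sharp$ for $z\ge R$. A large multiple of it, plus a larger constant, is a supersolution of $(P+\omega)w=|F|$. Solve $(P+\omega)w=F_\pm$ with zero data at time $s_0$, and let $s_0\to-\infty$. The monotone limits are pulsating. This defines a positive linear right inverse $G$ of $P+\omega$, and $G\omega=1$ by (∗).

The operator $\mathcal K\chi=G(\omega\chi)$ is compact and positive on $C(\operatorname{supp}\omega)$, and $\mathcal K1=1$. By (∗), $\ker(I-\mathcal K)$ consists of the constants. Evaluating at a minimum of $\chi$ shows that $1\notin\operatorname{ran}(I-\mathcal K)$. So $\chi=\mathcal K\chi+GF-\ell$ is solvable for some constant $\ell$. This formula extends $\chi$ to a solution of $P\chi=F-\ell\omega$ everywhere, and Schauder estimates bound its derivatives. If $d=1$, then $\chi$ is bounded for $z\ge0$, and Lemma 2.1 puts it in $\mathcal S$ after subtracting a constant. ∎

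**Lemma 2.3.** *If $d\in\{1,3\}$, there is a pulsating $\Lambda_1$ with bounded derivatives and $P\Lambda_1\ge\nu$. If $d=3$, there is also a pulsating $\Lambda_0$, bounded for $z\ge0$, with derivatives $O(\bar z^{-3/2})$ and $P\Lambda_0\ge\bar z^{-5/2}$.*

*Proof.* Take $\varphi=Z-\log Z$ for $\Lambda_1$ and $\varphi=-Z^{-1/2}$ for $\Lambda_0$. By (2.4), a multiple of $-\varphi^\sharp$ works for $z\ge R_1$, with $R_1$ large. Choose $R_2>R_1$ and $c'$ such that $\varphi^\sharp<c'$ near $z=R_1$ and $\varphi^\sharp>c'$ near $z=R_2$.

For large $M$, $Pe^{Mz}\le-e^{Mz}$ everywhere. Extend $\log J$ smoothly from $\{z\le-R\}$. For large $C$, the function $w_1=\log J-Ce^{Mz}$ satisfies $Pw_1\ge c$ on $\{z\le R_2\}$.

For large $C'$, the function $w_2=C'(c'-\varphi^\sharp)$ lies above $w_1$ near $R_1$ and below it near $R_2$. Join $w_1$ to $w_2$ by a smooth concave regularization of $\min(w_1,w_2)$, and multiply by a constant. ∎

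### 2.4 The effective equation

**Pushed case.** Put $\langle F\rangle=\ell(F)/\ell(1)$. Then $P\chi=F-\langle F\rangle$ is solvable in $\mathcal S$, and $\langle P\chi\rangle=0$ for $\chi\in\mathcal S$. Define $\xi=\langle Px\rangle$, so that $p\cdot\xi=1+\langle Pz\rangle=1$. Set
$$\mathbb X=p^\perp,\qquad X=y=x-(p\cdot x)\xi,\qquad Y=x-\xi s .$$
Since $\langle Py\rangle=0$, there is $\chi$ with components in $\mathcal S$ such that $\hat y=y+\chi$ solves $P\hat y=0$. In orthonormal coordinates on $p^\perp$, put
$$D_{ij}=\langle\Gamma(\hat y_i,\hat y_j)\rangle,\qquad Q_{ij}=\langle B(\hat y_i,\hat y_j)\rangle. \tag{2.6}$$
If $Dk\cdot k=0$, then $k\cdot\hat y$ is constant. So $k\cdot y$ is pulsating, which forces $k=0$. Thus $D>0$.

**Critical cases.** Put $\mathbb X=\{X:p\cdot X\ge0\}$, $Q=\lambda D$ and $y=x-(p\cdot x)\xi$. For a large $R'$, let
$$X=y+\xi\quad(z\le R'),\qquad X=Y+(d-1)\vartheta p/Z\quad(z\ge R'+1),$$
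and interpolate with a cutoff in $z$. Then $p\cdot X\ge1$. By (2.2) and (2.3),
$$PY=O(\nu),\qquad\Gamma(X_i,X_j)=D_{ij}+P\vartheta_{ij}+O(\nu),\qquad B(X_i,X_j)=\lambda(D_{ij}+P\vartheta_{ij})+O(\nu). \tag{2.7}$$

If $d=3$, put $\beta=Dp/(Dp\cdot p)$. The identity $P_0(ZY+2\vartheta p)=-2Dp$ gives
$$PX=-2Dp/(p\cdot X)+O(\bar z^{-3}). \tag{2.8}$$

If $d=1$, the components of $PX$ lie in $\mathcal S$. So $P(X+\chi)=\ell(PX)\omega$ for some $\chi$ with components in $\mathcal S$. Since $p\cdot(X+\chi)\to+\infty$ as $z\to+\infty$, (∗) forces $p\cdot\ell(PX)<0$. Hence
$$P(X+\chi)=-b\,\beta,\qquad p\cdot\beta=1, \tag{2.9}$$
where $\beta$ is a constant vector and $b$ is a positive multiple of $\omega$.

**All cases.** We have $Y=y+z\xi+O(1)$. For a function $\Theta(s,X)$ with $X\in\mathbb X$, define
$$\mathcal E[\Theta]=\mathcal P\Theta+Q\nabla\Theta\cdot\nabla\Theta,\qquad\mathcal P=\partial_s-D:\nabla^2-\mathbf 1_{d=3}\,\frac{2Dp\cdot\nabla}{p\cdot X}.$$

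## 3. From the effective equation to barriers

Let $\Theta=\Theta(s,X)$ and $m=m(s,Y)>0$ be smooth. They are always evaluated at $X(s,x)$ and $Y(s,x)$. Call $(\Theta,m)$ *$\pm$-admissible* on a set of points $(s,x)$, with constant $A_0$, if on that set:

1. $|\partial_s^j\nabla^k\Theta|+m^{-1}|\partial_s^j\nabla^km|\le A_0m^{2j+k}$ for $1\le j+k\le4$, where each function is differentiated in its own variables;
2. $\pm\mathcal E[\Theta]\ge m^{9/4}/A_0$ wherever $J\le m^{-4}$;
3. if $d=1$, then $\pm\beta\cdot\nabla\Theta\le A_0m^2\,p\cdot X$.

The set will be $\mathbb R^{1+N}$ or a cone
$$\mathcal D(\delta,s_0)=\{s\ge s_0,\ |Y|\le\delta s\}.$$
Extend $f$ smoothly to $u\in\mathbb R$.

**Proposition 3.1.** *If $(\Theta,m)$ is $\pm$-admissible and $m\le\delta_0(A_0)$, there is $\theta(s,x)$ with $|\theta-\Theta|\le m^{1/2}$ and $|\theta_s|\le\frac12$ such that*
$$w(s+\theta(s,x),x)=V(s,x)\mp m^3g(s,x)$$
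*defines a subsolution (upper sign) or a supersolution (lower sign) of (1.1).*

*Proof.* Write $\tilde O(F)$ for a quantity bounded by $C_\varepsilon m^{-\varepsilon}F$ for every $\varepsilon>0$. Put $\mathcal R[w]=w_t-Lw-f(x,w)$.

*Step 1: an identity.* Let $s=\sigma(t,x)$ invert $t=s+\theta(s,x)$, and write $F^\theta(t,x)=F(\sigma,x)$. Then
$$(\partial_t-L)F^\theta=(\partial_s-L)F+F_s(\sigma_t-1-L\sigma)-2\Gamma(F_s,\sigma)-F_{ss}\Gamma(\sigma,\sigma). \tag{3.1}$$
Take $F=V$ and substitute $\sigma_t=1/(1+\theta_s)$ and $\nabla\sigma=-\nabla\theta/(1+\theta_s)$. This gives
$$\mathcal R[V^\theta]=-\frac{h\,\mathcal N}{1+\theta_s},\qquad\mathcal N:=P\theta+\frac1h\,\partial_s\Big(\frac{h\,\Gamma(\theta,\theta)}{1+\theta_s}\Big).$$

Let $\zeta$ be a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We take
$$\theta=\Theta+\zeta(m^4J)\,\theta_1,$$
with $\theta_1$ defined in Steps 2 and 3. On the support of the cutoff, (2.5) gives $|z|\le C\log(1/m)$ in the stable ends. So functions of subexponential growth are $\tilde O(1)$ there. It will follow from the formulas that $\theta-\Theta=\tilde O(m^{3/4})$, and that the first and second derivatives of $\theta$ are $\tilde O(m)$. Hence
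$$\mathcal N=P\theta+B(\theta,\theta)+\tilde O(m^3),$$
and $\mathcal N$ is bounded. We claim that
$$\pm\mathcal N\ge m^{9/4}/(2A_0)\quad\text{where }J\le m^{-4}. \tag{3.2}$$
Below, subscripts on $\Theta$ denote $X$-derivatives, and repeated indices are summed.

*Step 2: the case $d=0$.* Solve $P\chi'_{ij}=\Gamma(\hat y_i,\hat y_j)-D_{ij}$ and $P\chi''_{ij}=Q_{ij}-B(\hat y_i,\hat y_j)$ in $\mathcal S$. Put
$$\theta_1=\chi_i\Theta_i+(\tfrac12\chi_i\chi_j+\chi'_{ij})\Theta_{ij}+\chi''_{ij}\Theta_i\Theta_j .$$
Using $P\chi=-Py$ and the product rule,
$$\begin{aligned}P(\Theta+\chi_i\Theta_i)&=\Theta_s+\Theta_{ij}\big(\chi_iPy_j-\Gamma(y_i,y_j)-2\Gamma(\chi_i,y_j)\big)+\tilde O(m^3)\\&=\Theta_s-\Theta_{ij}\big(\Gamma(\hat y_i,\hat y_j)+\tfrac12P(\chi_i\chi_j)\big)+\tilde O(m^3).\end{aligned}$$
Also $B(\theta,\theta)=\Theta_i\Theta_jB(\hat y_i,\hat y_j)+\tilde O(m^3)$. Thus $\mathcal N=\mathcal E[\Theta]+\tilde O(m^3)$, which gives (3.2).

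*Step 3: the cases $d=1,3$.* Put
$$\theta_1=\chi_i\Theta_i+\vartheta_{ij}(\Theta_{ij}-\lambda\Theta_i\Theta_j)\pm m^{7/4}\zeta(mZ)\Lambda_1\pm Km\Lambda_0 .$$
The first term is present only if $d=1$, and the last only if $d=3$. The terms of $P\theta$ are
$$\begin{aligned}
P\Theta&=\Theta_s+\Theta_iPX_i-\Theta_{ij}\Gamma(X_i,X_j),\\
P(\chi_i\Theta_i)&=\Theta_iP\chi_i+\tilde O(m^2\nu),\\
P\big(\vartheta_{ij}(\Theta_{ij}-\lambda\Theta_i\Theta_j)\big)&=(\Theta_{ij}-\lambda\Theta_i\Theta_j)P\vartheta_{ij}+O(m^3),\\
P\big(m^{7/4}\zeta(mZ)\Lambda_1\big)&=m^{7/4}\zeta(mZ)P\Lambda_1+\tilde O(m^{11/4}),\\
P(m\Lambda_0)&=mP\Lambda_0+\tilde O(m^2\nu+m^3).
\end{aligned}$$
For the fourth line, let $H=m^{7/4}\zeta(mZ)$. Since $PY=O(\nu)$, we have $\nabla H=O(m^{11/4})$ and $PH=O(m^{15/4}+m^{11/4}\nu)$. Moreover $\Lambda_1=\tilde O(\bar z)$, $\bar z\nu\le1$, and $\bar z\le C/m$ on the support of $H$. The fifth line uses $Pm=O(m^3+m^2\nu)$.

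Next, $\nabla\theta=\Theta_i\nabla X_i+\tilde O(m\nu+m^{7/4})$ and $\nabla\theta_s=\Theta_i\nabla\partial_sX_i+\tilde O(m\nu+m^{7/4})$. Hence
$$B(\theta,\theta)=\Theta_i\Theta_jB(X_i,X_j)+\tilde O(m^2\nu+m^{11/4}).$$
Add these expressions and use (2.7)–(2.9). If $d=3$, a large $K$ absorbs the error $O(m\bar z^{-3})$ coming from (2.8). If $d=1$, condition 3 gives $\mp b\,\beta\cdot\nabla\Theta\ge-Cm^2\nu$. Finally, $\nu\le Cm$ where $\zeta(mZ)\ne1$. Therefore
$$\pm\mathcal N\ge\pm\mathcal E[\Theta]+m^{7/4}\nu-\tilde O(m^2\nu+m^{11/4}),$$
which gives (3.2).

*Step 4: the additive term.* We have $\mp\mathcal R[w]=\pm h\mathcal N/(1+\theta_s)+\mathcal R_1$, where, by (3.1) and Taylor's formula,
$$\mathcal R_1=m^3(\partial_s-L-f_u(x,V))g+\tilde O(m^4)\,(g+|\partial g|+|\partial^2g|).$$
There are three regions.

- For $|z|\le R$, we have $h\ge c$ and $\mathcal R_1=O(m^3)$, so (3.2) dominates.
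- In a stable end, $\mathcal R_1\ge cm^3g$. There, either (3.2) holds or $h\mathcal N=O(h)=O(m^4g)$.
- For $d\ne0$ and $z\ge R$, we have $\mathcal R_1=0$ and (3.2) holds.

So $\mp\mathcal R[w]\ge0$ everywhere. ∎

Extend $u$ by $0$ to $t<0$. For a delay $\tau$ and a number $m$, consider these statements at a point $(s,x)$:
$$\begin{aligned}\mathsf B_+(\tau,m)&:\quad u(t,x)\ge V(s,x)-m^3g(s,x)\quad\text{for all }t\ge s+\tau,\\ \mathsf B_-(\tau,m)&:\quad u(t,x)\le V(s,x)+m^3g(s,x)\quad\text{for all }t\le s+\tau.\end{aligned}$$
The statement $\mathsf B_\pm$ remains true when $\pm\tau$ or $m$ increases.

**Corollary 3.2.** *Let $\mathcal D=\mathcal D(\delta,s_0)$, with $\delta$ small and $s_0$ large. Let $(\Theta,m)$ satisfy the hypotheses of Proposition 3.1 on $\mathcal D$, with $\Theta$ bounded below. If $\mathsf B_\pm(\Theta\mp m^{1/2},m)$ holds on $\partial\mathcal D$, then $\mathsf B_\pm(\Theta\pm m^{1/2},m)$ holds in $\mathcal D$.*

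*Proof.* Points of $\mathcal D$ have $x\notin\operatorname{supp}u_0$, where the extended $u$ is a solution for all real $t$. For each $\tau\ge0$, compare $w$ with $u(\cdot\pm\tau,\cdot)$ on the image of $\mathcal D$ under $(s,x)\mapsto(s+\theta,x)$. This image has compact intersection with each set $\{t\le t_0\}$. ∎

## 4. Planar barriers and the Wulff shape

Let $k\ne0$ be small. Require $k\in p^\perp$ if $d=0$, and $k\cdot\beta\ge0$ otherwise. Put $q_k=Qk\cdot k+|k|^{9/4}$. The pair $\Theta=k\cdot X-q_ks$, $m=|k|$ is $-$-admissible on $\mathbb R^{1+N}$. The resulting supersolution is positive, and exceeds $1$ on $\operatorname{supp}u_0$ at all large times. Hence, for some $t_k$,
$$\mathsf B_-(k\cdot X-q_ks-t_k,\ |k|)\quad\text{holds everywhere}. \tag{4.1}$$
Evaluate this at $nx$, with $z$ fixed and large, and let $n\to\infty$. By (K2),
$$T(x)\ge(1-q_k)\,p\cdot x+k\cdot y\quad\text{for all }x. \tag{4.2}$$

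*Proof of Theorem C.* Let $x\in\partial\mathcal W$ with $p\cdot x=1$. Then (4.2) gives $k\cdot(x-\xi)\le C|k|^2$. The restriction of $k$ to $p^\perp$ is arbitrary, since in the critical cases we can arrange $k\cdot\beta=0$ by adding a multiple of $p$. So $x=\xi$.

If a segment lies in $\partial\mathcal W$, choose $p\in\Sigma$ with $p\cdot x=1$ at its midpoint. Then $p\cdot x=1$ on the whole segment, so the segment is a point. This proves strict convexity. The same argument shows that the point $\xi$ of Theorem B is the vector $\xi$ of Section 2.

Suppose $p$ is critical, and let $I(v)=\sup_k(k\cdot v-\mu(k))$. The function $I$ is smooth near $\xi$, with $I(\xi)=0$ and $\nabla I(\xi)=\lambda p$. By (K3), each $p'\in\Sigma$ has some $r>0$ with $\mu(rp')\le r$, so $I(v)\ge r(p'\cdot v-1)$. Thus $\{I\le0\}\subset\mathcal W$. Since $p\cdot\xi=1$, the point $\xi$ lies on $\partial\mathcal W$ and is regular.

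Suppose $d=0$ and $\xi$ is regular. For small $v\in p^\perp$, (1.2) and (4.2) give $k\cdot v-q_k\le C|v|^2$. Taking $v=k/(2C)$ shows that $Q>0$. We claim that
$$T(\xi+v)=1+\tfrac14Q^{-1}v\cdot v+o(|v|^2). \tag{4.3}$$
The lower bound is (4.2) with $k=\frac12Q^{-1}v$.

For the upper bound, put $\tilde q_k=Qk\cdot k-|k|^{9/4}$, and define $p_k$ by $p_k\cdot x=(1-\tilde q_k)p\cdot x+k\cdot y$. The pair $(k\cdot y-\tilde q_ks,|k|)$ is $+$-admissible. Its subsolution has supremum less than $1$. It is negative where $p_k\cdot x-t$ is large, and exceeds $\frac12$ where $t-p_k\cdot x$ is large. If $\tau>0$ and $\tau p_k\in\Sigma$, this subsolution lies below a translate of the corresponding front, so $\tau\le1$.

As $v\to0$, a maximizer $p'\in\Sigma$ for $T(\xi+v)$ tends to $p$. By the inverse function theorem, $p'=\tau p_k$ with $k\to0$. Hence $T(\xi+v)\le1-\tilde q_k+k\cdot v$, and (4.3) follows. ∎

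From now on $\xi$ is regular, so $Q>0$ in all cases.

## 5. Self-similar delays

**Lemma 5.1.** *Let $\gamma$ be as in Theorem B. There is a smooth convex $\Phi\ge1$ on $\mathbb X$ such that*
$$\Theta_0=\gamma\log s+\rho,\qquad\rho=\Phi(X/\sqrt s),$$
*solves $\mathcal E[\Theta_0]=0$, with $\beta\cdot\nabla\rho=0$ on $\partial\mathbb X$ if $d=1$. Moreover $\Phi(\eta)\asymp1+|\eta|^2$, $|\nabla^j\Phi|\le C_j(1+|\eta|)^j$ for $j\ge1$, and, for some $c_1,C_1>0$,*
$$sQ\nabla\rho\cdot\nabla\rho-\gamma\ge c_1\rho-C_1. \tag{5.1}$$

*Proof.* For $d=0$ and $d=3$, take $\Phi=1+\frac14Q^{-1}\eta\cdot\eta$. If $d=0$, the equation holds with $\gamma=\frac12\operatorname{tr}(DQ^{-1})$, which is the stated value by (4.3). If $d=3$, it holds with $\gamma=N/(2\lambda)+1/\lambda$.

For $d=1$, let
$$G(\eta)=\int_0^\infty(p\cdot\eta_r)\,e^{-D^{-1}\eta_r\cdot\eta_r/4}\,dr,\qquad\eta_r=\eta+r\beta .$$
The function $s^{-N/2}G(X/\sqrt s)$ is the integral, along the ray $X+r\beta$, of $s^{-N/2-1}(p\cdot X)e^{-D^{-1}X\cdot X/(4s)}$. The latter solves $w_s=D:\nabla^2w$ and vanishes on $\partial\mathbb X$. So the former solves the same equation, with $\beta\cdot\nabla w=0$ on $\partial\mathbb X$. By the Hopf–Cole transformation, $\Phi=C-\lambda^{-1}\log G$ works, with $\gamma=N/(2\lambda)$.

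The integrand is log-concave in $(\eta,r)$, so $\Phi$ is convex by Prékopa's theorem. On $\mathbb X$ we have $p\cdot\eta_r\ge r$, hence $|\eta_r|\asymp|\eta|+r$. This gives $\Phi\asymp1+|\eta|^2$ for large $C$.

Now differentiate under the integral. The range $r\ge C(1+|\eta|)$ contributes $O(G)$. The Gaussian factor varies by a bounded ratio for $r\le2/(1+|\eta|)$, so its integral over $r>0$ is at most $C(1+|\eta|)G$. Together these give $|\nabla^jG|\le C_j(1+|\eta|)^jG$, and hence the bounds on $\nabla^j\Phi$.

In all cases, (5.1) follows from $\eta\cdot\nabla\Phi\ge\Phi(\eta)-\Phi(0)$. ∎

Given $0<a_-<1<a_+$ and $\alpha>0$, define
$$\Theta_\pm^\alpha=\Theta_0+(a_\pm-1)\Big(\frac{\rho^2}{s^\alpha+\rho}-M_\alpha s^{-\alpha}\Big),\qquad W=1-\frac{s^{2\alpha}}{(s^\alpha+\rho)^2}.$$
As $s\to\infty$, $\Theta_\pm^\alpha=\Theta_0+o(1)$ for bounded $\rho$, while $\Theta_\pm^\alpha=a_\pm\rho+O(s^\alpha)$ everywhere.

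**Lemma 5.2.** *There are $0<\alpha_0<\min(\frac18,c_1)$ and $c>0$ such that, for each $\alpha\le\alpha_0$ and a suitable constant $M_\alpha$,*
$$\pm\mathcal E[\Theta^\alpha_\pm]\ge cW\rho/s .$$
*Moreover $W\rho/s\ge\frac12(\rho/s)^{9/8}$ where $\rho\le s$.*

*Proof.* Let $a=a_\pm$ and $F(s,\rho)=\rho+(a-1)\rho^2/(s^\alpha+\rho)$. Then
$$F_\rho=1+(a-1)W\ge\min(a,1),\qquad|F_{\rho\rho}|\le|a-1|W/\rho,\qquad|F_s|\le|a-1|\alpha W\rho/s .$$
From $\mathcal E[\Theta_0]=0$ we get
$$\mathcal E[\gamma\log s+F]=F_s+(F_\rho-1)\big(F_\rho\,Q\nabla\rho\cdot\nabla\rho-\gamma/s\big)-F_{\rho\rho}\,D\nabla\rho\cdot\nabla\rho .$$
By (5.1) and $|\nabla\rho|^2\le C\rho/s$,
$$\frac{s\,\mathcal E[\Theta_\pm^\alpha]}{a-1}\ge W(c\rho-\alpha\rho-C)+\alpha M_\alpha s^{-\alpha}.$$
Take $\alpha_0\le c/2$. Where $\rho\le4C/c$, we have $W\le2\rho s^{-\alpha}$, and a large $M_\alpha$ absorbs the negative term. This proves the first claim. The second follows from $W\ge\frac12\min(1,\rho s^{-\alpha})\ge\frac12(\rho/s)^\alpha$ for $1\le\rho\le s$. ∎

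Put
$$m_0=(s+|Y|^2)^{1/2}/s .$$
The pair $(\Theta^\alpha_\pm,m_0)$ is $\pm$-admissible on every thin cone with $s_0\ge\delta^{-2}$ large, with a constant independent of the cone:

- Condition 1 follows from Lemma 5.1 and $|X|\le C(1+|Y|)$.
- Where $J\le m_0^{-4}\le s^2$, we have $|Y|\le|X|+C\log s$, so $m_0^2\le C\rho/s$. Condition 2 then follows from Lemma 5.2.
- Condition 3 follows from the boundary condition and the mean value theorem on the segment from $X$ to $X-(p\cdot X)\beta$.

## 6. The delay up to a bounded error

We first prove the classical large-deviation lower bound in the form we need.

**Lemma 6.1.** *In the critical cases, every solution $0\le u^\flat\le1$ of (1.1) with nonzero initial datum satisfies*
$$u^\flat(t,x)\ge\exp\big(-tI(x/t)_+-o(t)\big),$$
*uniformly for $x/t$ near $\xi$.*

*Proof.* Fix $v=\nabla\mu(k)$ and $\varepsilon>0$. Let $\varphi$ be the Bessel-type solution of $-D^k:\nabla^2\varphi=\varphi$ with $\varphi(0)=1$. It is negative on the boundary of some ellipsoid $\mathcal O$ centred at $0$. For large $l$, put
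$$H=\varphi(Y^k/l)+l^{-2}\vartheta^k:\nabla^2\varphi(Y^k/l)+l^{-1/2}.$$
By (2.2), $P^kH=l^{-2}\varphi+O(l^{-3})\le l^{-2}H$ on $\{Y^k\in l\mathcal O\}$, and $H<0$ on the boundary of this set. On this set $e_k\asymp e^{-I(v)t}$.

For small $\varepsilon_0$, the function $\varepsilon_0e^{-(I(v)_-+2\varepsilon)t}e_kH$ is therefore a subsolution of (1.1) wherever it is positive, and it lies below $u^\flat$ at $t=1$. So $u^\flat(t,vt)\ge ce^{-(I(v)_++2\varepsilon)t}$. Uniformity follows by taking a finite $\varepsilon$-net of velocities and Harnack chains of length $O(\varepsilon t)$. ∎

**Lemma 6.2.** *There are $0<a_-<1<a_+$ such that, for every small $\delta$, the statement $\mathsf B_\pm(a_\pm\rho\mp\sqrt s,\ \delta)$ holds on $\{|Y|=\delta s\}$ for large $s$.*

*Proof.* On this set $|X|\le C\delta s$, and one of two alternatives holds:

- (i) $|X|\ge\delta s/3$, so that $\rho\asymp\delta^2s$;
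- (ii) the point lies in a stable end and $|z|\ge c\delta s$.

*Sign $+$.* Take $a_+$ large and then $\delta\le1/a_+$. Let $t_*=s+a_+\rho-\sqrt s$. By (1.2), $T(x)\le s+z+C\delta^2s$.

If $z\le\delta^2s$, both alternatives give $t_*-T(x)\ge\delta^2s$. By (K2), $u(t,x)\to1$ uniformly for $t\ge t_*$. This suffices, because $\sup(V-\delta^3g)<1$.

If $z\ge\delta^2s$ and $d=0$, then $V-\delta^3g<0$ for large $s$.

If $z\ge\delta^2s$ and $d\ne0$, let $u^\flat$ have initial datum $u_0/2$. Choose $t_1$ with $u(t,\cdot)\ge u_0/2$ for all $t\ge t_1$. Then $u(t,x)\ge u^\flat(t',x)$ for all $t\ge t_*$, where $t'=t_*-t_1$. Taylor expansion of $I$ at $\xi$ gives
$$t'I(x/t')\le\lambda(z-a_+\rho)+C\delta^2s+o(s)\le\lambda(z-\delta^2s).$$
By Lemma 6.1 and Theorem A, $u(t,x)\ge e^{-\lambda z+\lambda\delta^2s-o(s)}\ge V(s,x)$.

*Sign $-$.* There are finitely many unit vectors $k_0$, in directions allowed in (4.1), such that each $X\in\mathbb X$ satisfies $k_0\cdot X\ge c|X|$ for one of them. In the critical cases this holds because $-\beta\notin\mathbb X$.

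Under (i), use (4.1) with $k=\varkappa\delta k_0$, where $\varkappa$ is small and fixed. Then $k\cdot X-q_ks\ge c'\delta^2s$, with $c'>0$ independent of $\delta$. A small $a_-$ therefore suffices.

Under (ii) with $z<0$, we have $V+\delta^3g\ge1$.

Under (ii) with $z>0$, we have $d=0$. The function $u(1,\cdot)$ is less than $1$ and has Gaussian decay, while $V$ decays at most exponentially by (2.1). So $u(t,x)\le V(t+C,x)$ for $t\ge1$. For $t\le s+a_-\rho+\sqrt s$, it follows that $u(t,x)\le Ce^{-r'(z-C\delta^2s)}\le\delta^3g$, since $r'>r$ and $z\ge c\delta s$. ∎

Fix these $a_\pm$. Call $C\in\mathbb R$ a *$\pm$-bound* if $\mathsf B_\pm(\Theta^\alpha_\pm+C,\,Km_0)$ holds in some cone, for some $\alpha\le\alpha_0$ and $K\ge1$.

**Proposition 6.3.** *The numbers $C_+=\inf\{+\text{-bounds}\}$ and $C_-=\sup\{-\text{-bounds}\}$ are finite, and $C_-\le C_+$.*

*Proof.* Apply Corollary 3.2 to $(\Theta_\pm^\alpha\pm C,m_0)$, with $\delta$ small and $s_0$ large. Lemma 6.2 gives the condition on the lateral boundary for all $C\ge0$. On the compact bottom $\{s=s_0\}$ it holds for large $C$, because $u\to1$ locally uniformly and $u=0$ for $t<0$. So bounds of both signs exist.

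Near the points $x=\xi s$ we have $\Theta^\alpha_\pm=\Theta_0+o(1)$, $m_0\to0$ and $V_s\ge c$. Hence no $-$-bound exceeds a $+$-bound. ∎

## 7. Local flatness

**Lemma 7.1.** *An entire solution $v$ of (1.1) that lies between two time translates of $V$ is a time translate of $V$. A bounded entire solution of $P_0w=0$ is constant.*

*Proof.* Write $v(t,x)=V(t+\varphi(t,x),x)$ with $\varphi$ bounded. Since $|v-V|\le Ch$, interior estimates give $|v_t|\le Ch$.

Fix $n\in\mathbb Z^N$. Let $\tau\ge0$ be the least number such that $v(t+\tau',x)\ge v(t+p\cdot n,x+n)$ everywhere, for all $\tau'\ge\tau$. Suppose $\tau>0$. The difference $H(t,x)=v(t+\tau,x)-v(t+p\cdot n,x+n)$ is a nonnegative solution of a linear equation, and $\inf H/h=0$ by minimality. Moreover
$$H/h\asymp\tau+\varphi(t+\tau,x)-\varphi(t+p\cdot n,x+n).$$
By Harnack's inequality, for each $j$ the right side can be made arbitrarily small at $j$ consecutive points of a progression with step $(p\cdot n-\tau,n)$. The sum telescopes and gives $j\tau\le2\|\varphi\|_\infty$, which fails for large $j$. So $\tau=0$. Applying this to $n$ and $-n$ shows that $v$ is pulsating.

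Next, the supremum and infimum of $\varphi$ on $\{z\le z_0\}$ are attained on $\{z=z_0\}$. For very negative $z_0$ this is the comparison principle, since $f_u<0$ near $u=1$. For other $z_0$ it then follows from the strong maximum principle.

Let $\varphi^*=\sup\varphi$. Then $\max_{z=z_0}\varphi\to\varphi^*$ as $z_0\to+\infty$. Harnack's inequality for the pulsating function $V(\cdot+\varphi^*,\cdot)-v$ gives $\min_{z=z_0}\varphi\to\varphi^*$ as well. So $\varphi\equiv\varphi^*$.

For $w$, let $S$ be the supremum of $w(t+\tau,x+n)-w(t,x)$, where $(\tau,n)\in\mathbb R\times\mathbb Z^N$. The same Harnack and telescoping argument excludes $S>0$. So $w$ is independent of $t$ and periodic in $x$, hence constant. ∎

Fix a closed ball $\mathcal B$ in the interior of $\mathbb X$. If $\mathbb X=\{0\}$, take $\mathcal B=\{0\}$ with counting measure.

**Lemma 7.2.** *Let $s_n\to\infty$, $X_n\in\sqrt{s_n}\,\mathcal B$ and $x_n=\xi s_n+X_n$. Along a subsequence there is $\tau_*\in\mathbb R$ such that*
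$$\frac{u(s+\Theta_0(s_n,X_n),x)}{V(s-\tau_*,x)}\to1,$$
*uniformly for $(s,x)$ at bounded distance from $(s_n,x_n)$.*

*Proof.* On such sets $\Theta_\pm^\alpha=\Theta_0(s_n,X_n)+o(1)$. By Proposition 6.3, the numerator lies between $V(s-C,x)-o(1)g$ and $V(s+C,x)+o(1)g$, with $C$ fixed.

If $d=0$, then $z_n=0$. Translate by the pulsating symmetry, pass to a limit, and apply the first part of Lemma 7.1.

If $d\ne0$, then $z_n\to+\infty$ and $g=0$ on these sets. The numerator divided by $z_n^{(d-1)/2}e^{-\lambda z}\psi$ converges, after translation, to an entire solution of $P_0w=0$ lying between two positive constants. Apply the second part of Lemma 7.1 and Theorem A. ∎

## 8. The constant term

**Proposition 8.1.** $C_+=C_-$.

*Proof.* Suppose $\Delta=(C_+-C_-)/2>0$, and let $C_0=(C_++C_-)/2$. For large $s_1$, consider the two closed sets of points $X\in\sqrt{s_1}\,\mathcal B$ defined by
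$$\pm\Big(u\big(s_1+\Theta_0(s_1,X)+C_0,\ \xi s_1+X\big)-V(s_1,\xi s_1+X)\Big)\ge0. \tag{8.1}$$
For one of the signs, along a sequence $s_1\to\infty$, the corresponding set $E$ has at least half the measure of the ball. Fix this sign. We shall construct a $\pm$-bound better than $C_\pm$.

*Step 1: an auxiliary function.* Let $0\le v\le1$ solve
$$\mathcal Av:=\mathcal Pv+2Q\nabla\rho\cdot\nabla v=0\quad(s>s_1),\qquad v(s_1,\cdot)=\mathbf 1_E .$$
If $d=1$, impose $\beta\cdot\nabla v=0$ on $\partial\mathbb X$. If $d=3$, change variables so that $D$ is the identity, and regard the normal variable as the radius in $\mathbb R^3$. The equation is then a smooth parabolic equation on $\mathbb R^{N+2}$. Put $m_1^2=m_0^2+(s-s_1)^{-1}$. We need three properties.

(a) *$|\partial_s^j\nabla^kv|\le Cm_1^{2j+k}$.* This is the Schauder estimate on cylinders of radius $c/m_1$. On such cylinders, Lemma 5.1 bounds the rescaled coefficients and their derivatives.

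(b) *Given $\delta,\eta>0$, there is $M$ such that, for large $s_1$, $v(s_1+\delta^{-2},X)\le\eta$ whenever $\operatorname{dist}(X,E)\ge M$.* The drift is bounded near $E$. So a local barrier gives $v\le\eta$ on $\{\operatorname{dist}(X,E)=M\}$ up to time $s_1+\delta^{-2}$. The maximum principle extends this to larger distances.

(c) *There is $c_2>0$, independent of $E$ and $s_1$, such that $v\ge c_2$ on $\{\rho\le s^{\alpha_0}\}$ for all large $s$.* Let $M_1=4C_1/c_1$. Scale invariance and positivity of the fundamental solution give $v(2s_1,\cdot)\ge2c_2$ on $\{\rho\le M_1\}$. By (5.1),
$$s\mathcal A\rho=sQ\nabla\rho\cdot\nabla\rho-\gamma\ge c_1\rho-C_1 .$$
Hence $\bar\rho=C_1/c_1+(2s_1/s)^{c_1}(\rho-C_1/c_1)$ satisfies $\mathcal A\bar\rho\ge0$. By comparison, $v\ge2c_2(1-\bar\rho/M_1)$ for $s\ge2s_1$. Since $\alpha_0<c_1$, (c) follows.

*Step 2: a new barrier.* Let $\varepsilon\le\min(1,\Delta/2)$ be small, and take $0<\eta<\varepsilon c_2^2/6$. Choose a $\pm$-bound $C$ with $|C-C_\pm|\le\eta$, with parameters $\alpha$ and $K$. Let $K'$ be a large multiple of $K$. Take $\delta$ small, less than half the aperture of the cone associated with $C$. On $\mathcal D(\delta,s_2)$, where $s_2=s_1+\delta^{-2}$, put
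$$\Theta=\Theta^\alpha_\pm+C\pm\big(2\eta-\varepsilon v^2+\delta^{1/4}-(s-s_1)^{-1/8}\big),\qquad m=K'm_1 .$$
For large $s_1$ we have $m\le2K'\delta$, so we may assume $\delta^{1/4}+m^{1/2}\le\eta$.

Using $\mathcal Av=0$ and $\nabla\Theta_\pm^\alpha=(1+(a_\pm-1)W)\nabla\rho$, we find
$$\begin{aligned}\pm\mathcal E[\Theta]={}&\pm\mathcal E[\Theta^\alpha_\pm]+\tfrac18(s-s_1)^{-9/8}+2\varepsilon\,D\nabla v\cdot\nabla v\\&\pm4\varepsilon^2v^2\,Q\nabla v\cdot\nabla v-4\varepsilon(a_\pm-1)vW\,Q\nabla\rho\cdot\nabla v .\end{aligned}$$
For small $\varepsilon$, the sum of the last three terms is at least $-O(\varepsilon)W\rho/s$, by Young's inequality. Lemma 5.2 then gives
$$\pm\mathcal E[\Theta]\ge c(\rho/s)^{9/8}+\tfrac18(s-s_1)^{-9/8}.$$
The required smallness of $\varepsilon$ does not depend on $\eta$, $\alpha$, $K$, $\delta$ or $s_1$. With (a), the argument at the end of Section 5 shows that $(\Theta,m)$ is $\pm$-admissible, with a constant independent of $\delta$ and $s_1$. So Corollary 3.2 applies for small $\delta$.

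*Step 3: boundary conditions.* We check $\mathsf B_\pm(\Theta\mp m^{1/2},m)$ on $\partial\mathcal D(\delta,s_2)$, for large $s_1$. On the lateral boundary it follows from Lemma 6.2. On the bottom $s=s_2$, at points where $v\le\eta$, it holds because $C$ is a $\pm$-bound.

At the remaining bottom points, $\operatorname{dist}(X,E)\le M$ by (b), and it suffices to prove
$$\mathsf B_\pm(\Theta_\pm^\alpha+C\mp\varepsilon,\ m). \tag{8.2}$$

Suppose first that $d=0$ and $|z|\ge M'$, with $M'=M'(\delta)$ large. Use the bound $C$ at the point $(s\mp2,x)$. This shift changes $m_0$ and $g$ by bounded factors. It changes $V$ by $O(h)$, which is at most $\delta^3g$ by (2.5). Since $\varepsilon\le1$ and $m^3\ge K'^3(\delta^3+m_0^3)$, we obtain (8.2).

Otherwise $(s,x)$ lies at bounded distance from a point $(s_1,\xi s_1+X')$ with $X'\in E$. In this region $V_s/V$ is bounded below by a positive constant. Apply Lemma 7.2 along any sequence of such points. By (8.1), $\pm(C_0-\tau_*)\ge0$. On the other hand, $\pm(C\mp\varepsilon-C_0)\ge\Delta/2$. So, for large $s_1$,
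$$\pm\big(u(t,x)-V(s,x)\big)\ge0$$
whenever $t-s-\Theta_\pm^\alpha$ lies between $C\mp\varepsilon$ and $C$. The other times in (8.2) are covered by the bound $C$. This proves (8.2).

*Step 4: improvement.* Corollary 3.2 now gives $\mathsf B_\pm(\Theta\pm m^{1/2},m)$ in $\mathcal D(\delta,s_2)$. Fix $s_1$ and let $s\to\infty$, so that $m\le2K'm_0$.

The difference $\pm(\Theta_\pm^{\alpha/2}-\Theta_\pm^\alpha)$ is at least $-o(1)$ everywhere. It tends to $+\infty$ uniformly on $\{\rho\ge s^\alpha\}$. On $\{\rho\le s^\alpha\}$, (c) gives $v\ge c_2$. Hence $C\pm(4\eta-\varepsilon c_2^2)$ is a $\pm$-bound, with exponent $\alpha/2$. Since $5\eta<\varepsilon c_2^2$, this contradicts the definition of $C_\pm$. ∎

*Proof of Theorem B.* Put $\tau_\infty=C_+=C_-$. For every $\eta>0$, the number $\tau_\infty\pm\eta$ is a $\pm$-bound. Given $(t,x)$ with $p\cdot x\ge0$ and $|y|\le M\sqrt t$, let
$$s=t-\gamma\log t-\Phi(y/\sqrt t)-\tau_\infty,\qquad z=p\cdot x-s .$$
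Fix a large $M'$ and consider four cases.

- If $|z|\le M'$, then $s+\Theta^\alpha_\pm+\tau_\infty=t+o(1)$ and $m_0\to0$. Since $u_t$ is bounded, $|u(t,x)-V(s,x)|\le C\eta+o(1)$.
- If $z\ge M'$, apply the $-$-bound at the point $(s',x)$ with $p\cdot x-s'=M'/2$. Since $\mathsf B_-$ covers all earlier times, $u(t,x)\le V(s',x)+o(1)$.
- If $z\le-M'$ and $p\cdot x\ge t/2$, apply the $+$-bound at the point $(s',x)$ with $p\cdot x-s'=-M'/2$. This gives $u(t,x)\ge V(s',x)-o(1)$.
- If $p\cdot x\le t/2$, then $T(x)\le2t/3$ for large $t$. Both $u(t,x)$ and $V(s,x)$ tend to $1$, by (K2).

In the second case, $u(t,x)$ and $V(s,x)$ are both close to $0$ when $M'$ is large. In the third, both are close to $1$. Letting $t\to\infty$, then $\eta\to0$ and $M'\to\infty$, completes the proof. ∎
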